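\documentclass{amsart}

\usepackage{amssymb}
\usepackage{tikz-cd}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title{Homotopy exponents of rationally elliptic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the elliptic half of Moore's Conjecture without excluding any primes. We prove that every rationally elliptic finite complex maps to a rationally contractible finite complex in such a way that the kernel on homotopy groups has an exponent at every prime. This reduces the elliptic half of the conjecture to complexes with finite reduced homology. We deduce that the exponent of the $p$-torsion in the $m$-th homotopy group of an elliptic complex is bounded by a polynomial in $m$, which extends a theorem of Barratt on suspensions. We also show that the exponent predicted by Moore exists modulo the centre of the homotopy Lie algebra.
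\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A central question in unstable homotopy theory is how far the rational homotopy type of a finite complex controls the torsion in its homotopy groups. In this paper a \emph{finite complex} is a space with the homotopy type of a simply-connected finite $CW$-complex. A finite complex $X$ is \emph{elliptic} if $\pi_*(X)\otimes\Q$ is finite dimensional, and \emph{hyperbolic} otherwise. It \emph{has an exponent at} a prime $p$ if a single power of $p$ annihilates all the $p$-torsion in $\pi_*(X)$. Moore's Conjecture predicts that an elliptic complex has an exponent at every prime, and that a hyperbolic complex has an exponent at none.

The hyperbolic half has been studied by Selick~\cite{Se}, Anick~\cite{A} and Stelzer~\cite{St}. More recently, inert maps have been applied to it by Huang and Theriault~\cite{HT} and by Basu, Chenery, Huang, Stanton and Theriault~\cite{BCHST}. The elliptic half asks for an upper bound on all torsion classes at once. The known general result is due to McGibbon and Wilkerson~\cite{MW}.

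\begin{theorem*}
Let $X$ be an elliptic complex. For all but finitely many primes $p$, the space $\Omega X$ is $p$-locally a finite product of spheres and loop spaces of spheres. In particular, $X$ has an exponent at these primes.
\end{theorem*}

At the excluded primes, exponents are known only for particular families. These include spheres~\cite{J,To}, finite $H$-spaces~\cite{L}, mod-$p^r$ Moore spaces with $p^r\neq 2$~\cite{CMN,Th}, and some complexes with few cells~\cite{NS}. For a complex with finite reduced homology, the theorem above excludes every prime at which the complex is nontrivial.

Short of an exponent, one can ask how fast the order of the torsion in $\pi_m(X)$ grows with $m$. Barratt~\cite{B} proved a polynomial bound for suspensions whose identity map has finite order. For spaces whose identity map only has finite order stably, Burklund and Senger~\cite[Theorem~A.23]{BS} gave an exponential bound. Both results require the space to be rationally contractible.

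Our main result applies to every elliptic complex at every prime.

\begin{theor}\end{theor}
\begin{theorem}
\label{thm:reduction}
Let $X$ be an elliptic complex. There are a finite complex $Z$ with $\widetilde H_*(Z;\Z)$ finite, a map $q\colon X\to Z$ and an integer $c\geq 0$ such that, for every prime $p$, the $p$-torsion in the kernel of
\[q_*\colon\pi_*(X)\longrightarrow\pi_*(Z)\]
is annihilated by $p^c$.
\end{theorem}

\begin{corollary}
\label{cor:equivalent}
For a prime $p$, the following are equivalent:
\begin{enumerate}
\item every elliptic complex has an exponent at $p$;
\item every simply-connected closed smooth manifold with the rational homology of a sphere has an exponent at $p$;
\item every finite complex with finite reduced homology has an exponent at $p$.
\end{enumerate}
\end{corollary}

We then bound the torsion in $\pi_*(Z)$. Say that a class in $\pi_*(\Omega X)$ is \emph{carried in dimension $w$} if it factors through a $CW$-complex of dimension at most $w$. Such classes can have arbitrarily large degree.

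\begin{theorem}
\label{thm:polynomial}
Let $X$ be an elliptic complex. There are integers $c\geq 0$ and $\nu\geq 1$ such that, for every prime $p$ and every $k\geq 0$, the integer $p^c\nu^k$ annihilates every $p$-torsion class in $\pi_*(\Omega X)$ that is carried in dimension $2^k-1$. In particular, if $p^e$ is the largest power of $p$ dividing $\nu$, then every $p$-torsion class in $\pi_m(X)$ has order at most
\[p^{\,c+e\lceil\log_2 m\rceil}\leq p^{\,c+e}\,m^{\,e\log_2p}.\]
\end{theorem}

For primes not dividing $\nu$, Theorem~\ref{thm:polynomial} recovers the exponent of McGibbon and Wilkerson, with no decomposition of $\Omega X$. At the other primes it extends Barratt's polynomial bound to all elliptic complexes. The first assertion fails without ellipticity. For the hyperbolic complexes of~\cite{HT,BCHST}, the orders of the torsion classes carried in dimension $w$ grow exponentially with $w$ (Proposition~\ref{prop:hyperbolic}).

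We do not prove the elliptic half of Moore's Conjecture. That would require removing the factor $\nu^k$, which is an open problem even for the mod-$2$ Moore space. We do obtain a bound independent of degree modulo the \emph{centre} of $\pi_*(X)$, the subgroup of classes whose Whitehead product with every class is zero.

\begin{theorem}
\label{thm:centre}
Let $X$ be an elliptic complex. There are integers $c\geq 0$ and $\nu\geq 1$ such that, for every prime $p$, the integer $p^c\nu$ annihilates
\begin{enumerate}
\item the $p$-torsion in the subgroup of $\pi_*(X)$ generated by Whitehead products;
\item the $p$-torsion in the quotient of $\pi_*(X)$ by its centre.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:reduction} treats a rational equivalence $A\to X$ of finite complexes like the inclusion of a subgroup of finite index. We first find one whose image in homotopy has an exponent at every prime. This uses fibrations by odd dimensional spheres to remove the even rational homotopy of $X$, an idea taken from~\cite[Proposition~2.3]{BCHST}, where it is applied to the bottom cells at large primes. We then show that the fibration $A\to X$ becomes trivial over a second rational equivalence $A'\to X$. This is the analogue of passing to a normal subgroup, and it is the main new step. The complex $Z$ is the mapping cone of $A'\to X$.

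Section~\ref{sec:vanishing} sets up the obstruction theory used throughout. Section~\ref{sec:towers} constructs $A$, and Section~\ref{sec:reduction} constructs $A'$ and proves Theorem~\ref{thm:reduction} and Corollary~\ref{cor:equivalent}. Theorem~\ref{thm:polynomial} is proved in Section~\ref{sec:polynomial}. Section~\ref{sec:applications} contains the proof of Theorem~\ref{thm:centre} and the comparison with hyperbolic complexes.

\section{Vanishing sequences and ex-spaces}
\label{sec:vanishing}

Spaces are pointed and have the homotopy type of $CW$-complexes. Fibres, quotients, pullbacks and pushouts are taken in the homotopy sense. We use Mather's cube theorems~\cite{M} in two forms: pullback preserves pushouts, and fibrations over the pieces of a pushout that agree on the overlap glue to a fibration over the pushout.

The fibre of a rational equivalence of simply-connected spaces is connected, and its homotopy groups are torsion abelian groups. They are finite if both spaces have finite type. In this section we build inverse sequences on which obstructions with such coefficients eventually vanish. They take the place of the self-maps used in the theory of $p$-universal spaces~\cite{MOT}, which need not exist for a general elliptic complex.

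Let $W_0\leftarrow W_1\leftarrow W_2\leftarrow\cdots$ be a sequence of spaces under a space $L$. Call it \emph{vanishing relative to $L$} if each group $H_i(W_a,L;\Z)$ is finitely generated and
\[\varinjlim_a H^*(W_a,L;\Z/p)=0\]
for every prime $p$. Call it \emph{bounded} if there is a $d$ such that $H_i(W_a,L;\Z)=0$ for all $a$ and all $i>d$. When $L$ is not mentioned it is the basepoint. Both properties pass to subsequences.

\begin{lemma}
\label{lem:lifting}
Let $\{W_a\}$ be vanishing relative to $L$, and let $g\colon Y\to Y'$ be a rational equivalence of simply-connected spaces. Assume that the sequence is bounded, or that the fibre of $g$ has only finitely many nonzero homotopy groups. Given a commutative square
\[\begin{tikzcd}
L\arrow[r]\arrow[d] & Y\arrow[d,"g"]\\
W_0\arrow[r] & Y',
\end{tikzcd}\]
the composite $W_a\to W_0\to Y'$ lifts to a map $W_a\to Y$ under $L$ for some $a$.
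\end{lemma}

\begin{proof}
We have $\varinjlim_a H^*(W_a,L;M)=0$ for every torsion abelian group $M$. For finite $M$ this follows from the coefficient sequence by induction on the order. The general case follows because the cohomology of a pair with finitely generated homology groups commutes with directed unions of coefficients.

As $Y$ and $Y'$ are simply-connected, $g$ has a Moore--Postnikov tower of principal fibrations~\cite[Theorem~4.71]{H}. Its fibres are $K(M_i,i)$ for $i\geq 1$, with $M_i$ a torsion group. Given a lift of $W_a$ under $L$ to stage $i-1$, the obstruction to lifting to stage $i$ lies in $H^{i+1}(W_a,L;M_i)$. It vanishes after increasing $a$. Under either assumption these groups are zero for all large $i$, independently of $a$. Hence $a$ has to be increased only finitely often.
\end{proof}

We need a fibrewise source of vanishing sequences; see~\cite{CJ} for fibrewise homotopy theory. Let $K$ be a finite complex. An \emph{ex-space} over $K$ is a fibration $\pi\colon E\to K$ with a section $s$. Write $\Gamma(E)$ for the space of sections, based at $s$. An element $f\in\pi_{n-1}(\Gamma(E))$ is a homotopy class of ex-maps $K\times S^{n-1}\to E$, and the pushout
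\[E\cup_f(K\times D^n)\]
is the ex-space obtained by \emph{attaching an $n$-cell}. This construction commutes with pullback along maps to $K$. In particular, its effect on the fibre is to attach an $n$-cell.

An ex-space is \emph{cellular} if it is equivalent to one obtained from $K$ by attaching a well-ordered set of cells of dimension at least $2$. The cells need not be attached in order of dimension. It is \emph{finite cellular} if there are finitely many cells, in which case its fibre is a finite complex. Since $K\times S^{n-1}$ has the homotopy type of a compact $CW$-complex, a cellular ex-space is the directed union of finite cellular ones. Over a point, the finite cellular ex-spaces are the finite complexes.

\begin{lemma}
\label{lem:cells}
Let $E$ be a finite cellular ex-space over $K$. There is a sequence $E=E_0\leftarrow E_1\leftarrow\cdots$ of finite cellular ex-spaces over $K$ such that
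\begin{enumerate}
\item each map is a rational equivalence on fibres;
\item for every map $L\to K$ from a finite complex, the sequence $\{L\times_KE_a\}$ is bounded and vanishing relative to $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the sequence so that the $E_a$ have cells of the same dimensions, attached in the same order, and so that $E_{a+1}\to E_a$ preserves the resulting filtration and has degree a nonzero multiple of $a!$ on each cell. Then (1) follows from the Five Lemma in rational homology. For (2), the filtration quotients of $(L\times_KE_a)/L$ have the form $L_+\wedge S^n$. For $a\geq p$ the maps between these quotients are zero in reduced mod-$p$ cohomology, so the direct limit is zero by exactness.

The construction is by induction on the number of cells. Write $E=D\cup_{f_0}(K\times D^n)$, and let $\{D_a\}$ be a sequence of the required kind for $D$. Let $\Phi_a$ be the ex-space obtained by taking the fibre of $D_{a+1}\to D_a$ over each point of $K$. The fibres of $\Phi_a$ are connected and have finite homotopy groups. By induction on the cells of $K$, the set $\pi_i(\Gamma(\Phi_a))$ is finite for every $i\geq 0$. The exact sequence
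\[\pi_{n-1}(\Gamma(D_{a+1}))\longrightarrow\pi_{n-1}(\Gamma(D_a))\longrightarrow\pi_{n-2}(\Gamma(\Phi_a))\]
then shows that the image of the first map has finite index. So, given $f_a\in\pi_{n-1}(\Gamma(D_a))$, there is a positive multiple $k$ of $a!$ such that the $k$-th multiple of $f_a$ (its $k$-th power if $n=2$) lifts to a class $f_{a+1}$. Put $E_a=D_a\cup_{f_a}(K\times D^n)$. The map $D_{a+1}\to D_a$ extends to a map $E_{a+1}\to E_a$ of degree $k$ on the last cell.
\end{proof}

The following lemma is where ellipticity will enter in Section~\ref{sec:reduction}.

\begin{lemma}
\label{lem:cellular}
Let $T$ be a simply-connected space with finitely many nonzero homotopy groups, and let $g\colon K\to T$ be a map. Then $K\times T$, with section $(1,g)$, is a cellular ex-space over $K$.
\end{lemma}

\begin{proof}
We induct up the Postnikov tower of $T$, starting from a point. Let $T\to T'$ be a principal fibration with fibre $G=K(M,n)$, where $n\geq 2$. Give $G$ a cell structure with one vertex and no $1$-cells. By induction $K\times T'$ is cellular, say with stages $E'_\alpha$, where $E'_0=K$ is the section. Let $E_\alpha\to E'_\alpha$ be the pullback of the principal $G$-fibration $K\times T\to K\times T'$.

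The section $(1,g)$ trivialises this fibration over $E'_0$. Thus $E_0$ is $K\times G$ with the constant section, which is cellular. Suppose that $E'_{\alpha+1}$ is obtained from $E'_\alpha$ by attaching $K\times D^i$. The attaching map sends $K\times\{*\}$ to the section. Since $K\times\{*\}\to K\times D^i$ is a homotopy equivalence, the trivialisation over the section extends to one over $K\times D^i$. Hence $E_{\alpha+1}$ is the pushout of ex-spaces
\[E_\alpha\longleftarrow K\times(S^{i-1}\times G)\longrightarrow K\times(D^i\times G).\]
Now $D^i\times G$ is obtained from $S^{i-1}\times G$ by attaching cells of dimension at least $2$. The attaching maps may be taken to be pointed, as $S^{i-1}\times G$ is connected. So $E_{\alpha+1}$ is obtained from $E_\alpha$ by attaching cells of dimension at least $2$. Passing to unions at limit stages completes the proof.
\end{proof}

\section{Spherical towers}
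\label{sec:towers}

The aim of this section is the following statement.

\begin{proposition}
\label{prop:virtual}
Let $X$ be an elliptic complex. There are a rational equivalence of finite complexes $i\colon A\to X$ and an integer $c\geq 0$ such that, for every prime $p$, the $p$-torsion in the image of $i_*\colon\pi_*(A)\to\pi_*(X)$ is annihilated by $p^c$.
\end{proposition}

A \emph{spherical tower} over a space $K$ is a finite composite $N\to\cdots\to K$ of oriented fibrations whose fibres are odd dimensional spheres. Circles are allowed. We need three lemmas on such towers.

For $n\geq 1$, let $M_k$ be the space of unpointed self-maps of $S^{2n-1}$ of degree $k$. The classifying space $B_n$ of the monoid $M_1$ is simply-connected and carries the universal oriented $S^{2n-1}$-fibration. The fibre of the evaluation map $M_k\to S^{2n-1}$ is a component of $\Omega^{2n-1}S^{2n-1}$, so it has finite homotopy groups. It follows that the Euler class $B_n\to K(\Q,2n)$ is a rational equivalence, and that the universal fibration rationalises to the path fibration.

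\begin{lemma}
\label{lem:realise}
Let $K$ be a finite complex and let $R\to K_\Q$ be a map of simply-connected rational spaces. Suppose that the homotopy of its fibre is finite dimensional and concentrated in odd degrees greater than $1$. Then there is a spherical tower $N\to K$, with spheres of dimension at least $3$, such that $N_\Q\simeq R$.
\end{lemma}

\begin{proof}
The Moore--Postnikov tower of $R\to K_\Q$ refines to a finite tower of principal fibrations with fibres $K(\Q,2n-1)$, where $n\geq 2$. The total space of an $S^{2n-1}$-fibration over a finite complex is again a finite complex. It is therefore enough to show that every $e\in H^{2n}(K;\Q)$, after multiplication by a nonzero rational number, is the Euler class of a map $K\to B_n$.

Choose $d\geq\max(\dim K,2n)$ and let $P_dB_n$ be the $d$-th Postnikov section. Consider the sequence in which every space is $K(\Z,2n)$ and the $a$-th map is multiplication by $a!$. It is vanishing, since the mod-$p$ cohomology ring of $K(\Z,2n)$ is generated by Steenrod operations on the fundamental class. Apply Lemma~\ref{lem:lifting} to $P_dB_n\to K(\Q,2n)$. This gives a map $K(\Z,2n)\to P_dB_n$ which pulls the Euler class back to a nonzero multiple of the fundamental class. Precompose it with a map $K\to K(\Z,2n)$ representing a positive multiple of $e$. The result lifts to $B_n$ because $\dim K\leq d$.
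\end{proof}

\begin{lemma}
\label{lem:towers}
Let $N\to K$ be a spherical tower, and let $K=K_0\leftarrow K_1\leftarrow\cdots$ be a bounded vanishing sequence of connected spaces. After passing to a subsequence containing $K_0$, there is a bounded vanishing sequence $N=N_0\leftarrow N_1\leftarrow\cdots$ such that
\begin{enumerate}
\item $N_a$ is a spherical tower over $K_a$, with spheres of the same dimensions as those of $N$;
\item $N_{a+1}\to N_a$ is a map of towers covering $K_{a+1}\to K_a$, of nonzero degree on each sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on the height of the tower, we may assume that $N\to K$ is a single $S^{2n-1}$-fibration.

Fix $k\geq 1$. Let $B''$ be the Borel construction for the two actions of $M_1$ on $M_k$ by composition. It carries two oriented $S^{2n-1}$-fibrations and a fibrewise map of degree $k$ between them. Let $B''\to B_n$ classify the target. Its fibre $J$ is the Borel construction for precomposition, so there is a homotopy fibration
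\[M_1\longrightarrow M_k\longrightarrow J\]
in which the first map is composition with a fixed map of degree $k$. Under evaluation this covers a degree $k$ map of $S^{2n-1}$, so $J$ is connected and has finite homotopy groups. Consequently, if $B'$ is the universal cover of $B''$, then $B'\to B_n$ is a rational equivalence.

Suppose that $N_a\to K_a$ has been constructed, and take $k=a!$. By Lemma~\ref{lem:lifting}, there is a $b>a$ such that the composite of $K_b\to K_a$ with the classifying map $K_a\to B_n$ lifts to $B'$. Discard the terms between $K_a$ and $K_b$, so that $b=a+1$. The lift gives an oriented $S^{2n-1}$-fibration $N_{a+1}\to K_{a+1}$ and a map $N_{a+1}\to N_a$ of degree $a!$ on fibres.

In the Gysin sequence
\[\widetilde H^j(K_a;\Z/p)\longrightarrow\widetilde H^j(N_a;\Z/p)\longrightarrow H^{j-2n+1}(K_a;\Z/p),\]
the transition map on the right hand term is $a!$ times the map induced by $K_{a+1}\to K_a$. Both outer terms therefore have zero direct limit, and so does the middle one. The integral Gysin sequence gives finite generation and boundedness.
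\end{proof}

\begin{lemma}
\label{lem:odd}
Let $X$ be an elliptic complex. There are a spherical tower $N$ over $X$ and a spherical tower $S$ over a point, both simply-connected, and a rational equivalence $S\to N$.
\end{lemma}

\begin{proof}
Let $X'$ be the fibre of the map $X\to K(\pi_2(X)/\mathrm{torsion},2)$ that induces the quotient map on $\pi_2$. It is a tower of circle bundles over $X$, and it is an elliptic complex with $\pi_2(X')$ finite. Choose $d$ such that $\pi_j(X'_\Q)=0$ for $j>d$.

Let $V\to X'$ be a map from a finite wedge of odd dimensional spheres which represents a basis of $\pi_{\mathrm{odd}}(X')\otimes\Q$. Its rationalisation factors through the Postnikov section $R=P_d(V_\Q)$. By Hilton's theorem, $\pi_*(R)$ is finite dimensional and concentrated in odd degrees. The map $R\to X'_\Q$ is onto on odd homotopy groups, and $\pi_2(X'_\Q)=0$. The long exact sequence then shows that the homotopy of its fibre is finite dimensional and concentrated in odd degrees greater than $1$. By Lemma~\ref{lem:realise} there is a spherical tower $N\to X'$ with $N_\Q\simeq R$.

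Applying Lemma~\ref{lem:realise} again, with $K$ a point, gives a simply-connected spherical tower $S_0$ over a point and a rational equivalence $S_0\to N_\Q$. Lemma~\ref{lem:towers} extends $S_0$ to a bounded vanishing sequence $\{S_a\}$ of such towers, whose maps are rational equivalences. By Lemma~\ref{lem:lifting}, some $S_a\to N_\Q$ lifts to $N$. Take $S=S_a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:virtual}]
Take $S\to N\to X$ as in Lemma~\ref{lem:odd}. By Lemma~\ref{lem:cells} over a point, there is a bounded vanishing sequence $X=X_0\leftarrow X_1\leftarrow\cdots$ of finite complexes and rational equivalences. By Lemma~\ref{lem:towers}, we may assume that it is covered by a bounded vanishing sequence of spherical towers $N_a\to X_a$ with $N_0=N$. By Lemma~\ref{lem:lifting}, some $N_a\to N$ lifts to $S$. Put $A=X_a$. We obtain a homotopy commutative square
\begin{equation}
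\label{eq:square}
\begin{tikzcd}
N_a\arrow[r]\arrow[d] & S\arrow[d]\\
A\arrow[r,"i"] & X
\end{tikzcd}
\end{equation}
in which $S$ and the fibre $P$ of $N_a\to A$ are spherical towers over a point.

By James~\cite{J} for $p=2$ and Toda~\cite{To} for odd $p$, the $p$-torsion in $\pi_*(S^{2n+1})$ is annihilated by $p^{2n}$. Hence there are integers $m_0$ and $c'$, independent of $p$, such that $p^{c'}$ annihilates $\pi_{m-1}(P)_{(p)}$ and $\pi_m(S)_{(p)}$ for all $m\geq m_0$. Let $x\in\pi_m(A)_{(p)}$ with $m\geq m_0$. Then $p^{c'}x$ lifts to $\pi_m(N_a)_{(p)}$. By~\eqref{eq:square}, $p^{c'}i_*(x)$ comes from $\pi_m(S)_{(p)}$, so $p^{2c'}i_*(x)=0$. The torsion subgroup of $\bigoplus_{m<m_0}\pi_m(X)$ is finite, so any sufficiently large $c$ has the required property.
\end{proof}

\section{Reduction to rationally contractible complexes}
\label{sec:reduction}

If $H$ has finite index in a group $G$, then some subgroup of finite index acts trivially on $G/H$. In this section we prove the corresponding statement for elliptic complexes, and deduce Theorem~\ref{thm:reduction}.

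\begin{proposition}
\label{prop:normal}
Let $X$ be an elliptic complex, and let $i\colon A\to X$ be a rational equivalence of finite complexes with fibre $F$. Then there is a rational equivalence of finite complexes $i'\colon A'\to X$ such that the pullback of $i$ along $i'$ is equivalent to the projection $A'\times F\to A'$.
\end{proposition}

In general $F$ is infinite dimensional, so there are infinitely many obstructions to constructing a trivialisation directly. The proof replaces them by two lifting problems on finite complexes.

\begin{proof}
Since $X$ is elliptic, the map $g\colon X\to T$ to a sufficiently high Postnikov section is a rational equivalence. By Lemma~\ref{lem:cellular}, the ex-space $X\times T$ over $X$, with section $(1,g)$, is a directed union of finite cellular ex-spaces. The union of their fibres is $T$, and $X$ is finite, so $g$ factors through one of these fibres. Thus there are a finite cellular ex-space $E_0$ over $X$ with fibre $W_0$, and maps
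\[\tau\colon E_0\longrightarrow T,\qquad h\colon X\longrightarrow W_0,\]
such that $\tau\circ s\simeq g$ and $\tau|_{W_0}\circ h\simeq g$. Let $\{E_a\}$ be the sequence given by Lemma~\ref{lem:cells}, and let $W_a$ be the fibre of $E_a$. We also write $\tau$ for the composite $E_a\to E_0\to T$.

The sequence $\{E_a\}$ is bounded and vanishing relative to $X$. Applying Lemma~\ref{lem:lifting} to $g$ gives, for all large $a$, compatible maps
\[t\colon E_a\longrightarrow X\quad\text{with}\quad t\circ s\simeq 1_X\quad\text{and}\quad g\circ t\simeq\tau.\]
Next, the sequence $\{A\times_XE_a\}$ is bounded and vanishing relative to $A$, where the pullback is formed using the projection $\pi\colon E_a\to X$. The composite $A\times_XE_a\to E_a\xrightarrow{t}X$ restricts to $i$ on the section. Applying Lemma~\ref{lem:lifting} to $i$ gives an index $b$ and a commutative diagram
\begin{equation}
\label{eq:retract}
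\begin{tikzcd}
A\arrow[r]\arrow[d,"i"] & A\times_XE_b\arrow[r]\arrow[d] & A\arrow[d,"i"]\\
X\arrow[r,"s"] & E_b\arrow[r,"t"] & X
\end{tikzcd}
\end{equation}
in which both horizontal composites are homotopic to the identity.

The left square of~\eqref{eq:retract} is a pullback because $\pi\circ s=1_X$. The outer rectangle is a pullback because its horizontal maps are homotopy equivalences. So the right square induces an equivalence on the vertical fibres over the basepoint. As $E_b$ is connected, it is a pullback. In other words, the pullbacks of $i$ along the two maps $\pi,t\colon E_b\to X$ are equivalent. The map $\pi$ is constant on $W_b$. Hence the pullback of $i$ along $t|_{W_b}\colon W_b\to X$ is trivial.

It remains to find a rational equivalence that factors through $t|_{W_b}$. By Lemma~\ref{lem:cells} over a point, there is a bounded vanishing sequence $X=X_0\leftarrow X_1\leftarrow\cdots$ of finite complexes and rational equivalences. The map $W_b\to W_0$ is a rational equivalence, so by Lemma~\ref{lem:lifting} some composite $X_a\to X\xrightarrow{h}W_0$ lifts to a map $h'\colon X_a\to W_b$. Put $A'=X_a$ and $i'=t|_{W_b}\circ h'$. Then $g\circ i'\simeq\tau|_{W_b}\circ h'$ is homotopic to the rational equivalence $X_a\to X\xrightarrow{g}T$. Since $g$ is a rational equivalence, so is $i'$.
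\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Take $i\colon A\to X$ and $c$ from Proposition~\ref{prop:virtual}, and then $i'\colon A'\to X$ from Proposition~\ref{prop:normal}. Define $Z$ and $q$ by the homotopy cofibration
\[A'\xrightarrow{i'}X\xrightarrow{q}Z.\]
Then $Z$ is a finite complex, and its reduced homology is finite because $i'$ is a rational equivalence. Both squares in the diagram
\[\begin{tikzcd}
F\arrow[d] & A'\times F\arrow[l]\arrow[r]\arrow[d] & A\arrow[d,"i"]\\
{*} & A'\arrow[l]\arrow[r,"i'"] & X
\end{tikzcd}\]
are pullbacks. Taking pushouts of the rows gives a map $\widehat A\to Z$ whose pullback along $q$ is $i$. If $x\in\pi_m(X)$ and $q_*(x)=0$, then $q\circ x$ lifts to $\widehat A$, so $x$ lifts to $A$. Thus the kernel of $q_*$ is contained in the image of $i_*$, and its $p$-torsion is annihilated by $p^c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equivalent}]
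A simply-connected rational homology sphere is elliptic, so (1) implies (2). Theorem~\ref{thm:reduction} shows that (3) implies (1).

Assume (2), and let $Z$ be a finite complex with finite reduced homology. Choose a compact smooth submanifold $U\subset\mathbb R^d$ of codimension zero with $U\simeq Z$ and $d\geq 3$. Let $M=\partial(U\times[0,1])$ be its double. By Lefschetz duality, $\partial U$ and $M$ are rational homology spheres. In particular $\partial U$ is connected, so $M$ is simply-connected by van Kampen's theorem. Therefore $M$ has an exponent at $p$, and so does its retract $U$.
\end{proof}

\section{A polynomial bound for torsion}
\label{sec:polynomial}

In this section we prove Theorem~\ref{thm:polynomial}. Barratt's theorem does not apply to the complex $Z$, which need not be a suspension. We work with $\Sigma\Omega Z$ instead, and show that it is enough for its identity map to have finite order stably.

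\begin{lemma}
\label{lem:stable}
If $Z$ is a finite complex with finite reduced homology, then the identity map of the suspension spectrum $\Sigma^\infty\Omega Z$ has finite order.
\end{lemma}

\begin{proof}
Choose a homology decomposition $*=Z_1\to Z_2\to\cdots\to Z_d\simeq Z$; see~\cite[Theorem~4H.3]{H}. Here $Z_j$ is obtained from $Z_{j-1}$ by attaching a cone, and $Z_j/Z_{j-1}$ is a Moore space of the finite group $H_j(Z;\Z)$. The identity map of $\Sigma^\infty(Z_j/Z_{j-1})$ therefore has finite order, say $\nu_j$.

Let $F_j$ be the fibre of $Z_j\to Z$, so that $F_1\simeq\Omega Z$ and $F_d$ is contractible. The path fibration is trivial over a cone, which gives
\[F_j/F_{j-1}\simeq(Z_j/Z_{j-1})\wedge(\Omega Z)_+.\]
So $\nu_j$ annihilates the identity map of $\Sigma^\infty(F_j/F_{j-1})$. If two terms in a cofibration of spectra have identity maps annihilated by $u$ and $v$, then $uv$ annihilates that of the third. Hence $\nu_2\cdots\nu_d$ annihilates the identity map of $\Sigma^\infty\Omega Z$.
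\end{proof}

\begin{proposition}
\label{prop:power}
Let $Z$ be a simply-connected space, and suppose that $\nu\geq 1$ annihilates the identity map of $\Sigma^\infty\Omega Z$. Then for every $k\geq 0$, the $\nu^k$-th power map on $\Omega Z$ factors through a $(2^k-1)$-connected space.
\end{proposition}

\begin{proof}
Let $C=\Sigma\Omega Z$, and let $\phi\colon C\to C$ have degree $\nu$ on the suspension coordinate. By hypothesis $\phi$ is stably null homotopic. We claim that the iterate $\phi^k$ factors as
\[C\xrightarrow{\alpha_k}W_k\xrightarrow{\beta_k}C\]
with $W_k$ a $2^k$-connected space. For $k=0$, take $W_0=C$.

Given the factorisation for $k$, define $W_{k+1}$ by the homotopy fibration
\[W_{k+1}\longrightarrow W_k\longrightarrow\Omega^\infty\Sigma^\infty W_k.\]
By the Freudenthal suspension theorem, $W_{k+1}$ is $2^{k+1}$-connected. The composite $\alpha_k\circ\phi$ is stably null homotopic, so it lifts to $W_{k+1}$. Thus $\phi^{k+1}\simeq\beta_k\circ\alpha_k\circ\phi$ factors through $W_{k+1}$, proving the claim.

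The $\nu^k$-th power map on $\Omega Z$ is the adjoint of $C\xrightarrow{\phi^k}C\xrightarrow{\mathrm{ev}}Z$, where $\mathrm{ev}$ is the evaluation map. It therefore factors through $\Omega W_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polynomial}]
Take $q\colon X\to Z$ and $c$ from Theorem~\ref{thm:reduction}. Let $\nu$ be the order of the identity map of $\Sigma^\infty\Omega Z$, which is finite by Lemma~\ref{lem:stable}. Let $x\in\pi_*(\Omega X)$ be a $p$-torsion class that factors through a map $f\colon Y\to\Omega X$, where $\dim Y\leq 2^k-1$. By Proposition~\ref{prop:power}, the composite
\[Y\xrightarrow{f}\Omega X\xrightarrow{\Omega q}\Omega Z\xrightarrow{\nu^k}\Omega Z\]
is null homotopic. Hence $\nu^kx$ is a $p$-torsion class in the kernel of $(\Omega q)_*$, and $p^c\nu^kx=0$.

For the last assertion, every class in $\pi_m(X)\cong\pi_{m-1}(\Omega X)$ is carried in dimension $m-1$, so we may take $k=\lceil\log_2m\rceil$.
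\end{proof}

\section{Whitehead products and hyperbolic complexes}
\label{sec:applications}

A Whitehead product depends on its factor of lower degree only through a stable homotopy class of the loop space. Together with Lemma~\ref{lem:stable}, this removes the dependence on degree.

\begin{proof}[Proof of Theorem~\ref{thm:centre}]
Take $q\colon X\to Z$, $c$ and $\nu$ as in the proof of Theorem~\ref{thm:polynomial}. We first show that $\nu$ annihilates every Whitehead product in $Z$. Let $x\in\pi_{a+1}(Z)$ and $y\in\pi_{b+1}(Z)$, where we may assume that $1\leq a\leq b$. Let $\tilde x\colon S^a\to\Omega Z$ be the adjoint of $x$. By naturality of the generalised Whitehead product, $[y,x]$ is the composite
\[\Sigma S^b\wedge S^a\xrightarrow{\Sigma^{b+1}\tilde x}\Sigma S^b\wedge\Omega Z\xrightarrow{[y,\mathrm{ev}]}Z.\]
The space $\Sigma^{b+1}\Omega Z$ is $(b+1)$-connected and $a+b+1\leq 2(b+1)$. So the first map lies in the stable range and is annihilated by $\nu$. Hence $\nu[y,x]=0$.

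If $z\in\pi_*(X)$ is a $p$-torsion class that is a sum of Whitehead products, it follows that $q_*(\nu z)=0$. Theorem~\ref{thm:reduction} gives $p^c\nu z=0$, proving (1). For (2), suppose that $p^jx$ is central for some $j$. Then $[x,y]$ is $p$-torsion for every $y$. By (1), $[p^c\nu x,y]=0$ for every $y$, so $p^c\nu x$ is central.
\end{proof}

Finally, we show that Theorems~\ref{thm:reduction} and~\ref{thm:polynomial} distinguish elliptic complexes from the standard hyperbolic examples. The hypothesis below holds for the lower skeleta of the Poincar\'e duality complexes in~\cite[Theorem~5.2]{BCHST}, outside an explicit finite set of primes.

\begin{proposition}
\label{prop:hyperbolic}
Let $p$ be an odd prime and let $X$ be a finite complex. Suppose that $\Omega(S^a\vee S^b)$ is a $p$-local retract of $\Omega X$ for some $a,b\geq 2$. Then for infinitely many $n$ there is a $p$-torsion class in $\pi_*(\Omega X)$ of order at least $p^{n-1}$ that is carried in dimension $2n$. In particular, the conclusions of Theorems~\ref{thm:reduction} and~\ref{thm:polynomial} fail for $X$.
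\end{proposition}

\begin{proof}
By the Hilton--Milnor theorem and the $p$-local splitting $\Omega S^{2j}\simeq S^{2j-1}\times\Omega S^{4j-1}$, the space $\Omega S^{2n+1}$ is a $p$-local retract of $\Omega X$ for infinitely many $n\geq 2$. Fix such an $n$. A multiple, prime to $p$, of the bottom cell of this retract is represented by a map $f\colon S^{2n}\to\Omega X$.

Gray~\cite{G} showed that $\pi_*(S^{2n-1})$ contains a $p$-torsion class $\gamma$ whose stable image has order $p^{n-1}$. The retraction sends $f\circ\Sigma\gamma$ to a unit multiple of the adjoint of $\Sigma^2\gamma$. So $f\circ\Sigma\gamma$ has order at least $p^{n-1}$, and it is carried in dimension $2n$.

The first assertion of Theorem~\ref{thm:polynomial} would bound this order by a polynomial in $n$, so it fails for $X$. Its proof used only the conclusion of Theorem~\ref{thm:reduction}, which must therefore fail as well.
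\end{proof}

\end{document}
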